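\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\mc}{\mathcal}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Oi}{O(\rho^{-\infty})}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Polynomial spectral gaps]{Weak gratings and strong mirrors:\\ polynomial spectral gaps for smooth potentials\\ in dimensions two and higher}
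\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study high energy spectral gaps of $H=-\Delta+V$ on $\R^d$, where $V$ is bounded with all its derivatives. For $d=1$ these gaps shrink faster than any power of the energy, and a conjecture of Parnovski and Shterenberg would imply the same in all dimensions. We show that for every $d\ge2$ there are such potentials with gaps of length at least $\rho^{-K(d)}$ at arbitrarily large energies $\rho^2$. This behaviour is generic among smooth limit-periodic potentials, and for them the conjectured expansion of the spectral function fails at every point.
\end{abstract}

\maketitle

\section{Introduction}

Let $H(V):=-\Delta+V$ act in $L^2(\R^d)$, where $V$ is real and belongs to the space $C_b^\infty(\R^d)$ of functions bounded together with all their derivatives. We ask how long a spectral gap near a large energy $\rho^2$ can be. For $d=1$, Galkowski, Parnovski and Shterenberg \cite{GPS} showed that its length is $\Oi$. Our first result says that this is special to the line.

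\begin{theorem}\label{t:main}
For every $d\ge2$ there are $K>0$, a real $V\in C_b^\infty(\R^d)$ and a sequence $\rho_n\to\infty$ such that
\begin{equation}\label{e:gaps}
\spec H(V)\cap[\rho_n^2-\rho_n^{-K},\rho_n^2+\rho_n^{-K}]=\emptyset,\qquad n=1,2,\dots
\end{equation}
\end{theorem}

A power of $\rho$ is the correct scale, since the gaps are always $O(\rho^{-2/5})$; see Appendix~\ref{a:upper}. We do not determine the best exponent.

The question comes from spectral asymptotics. Let $\mc N(\rho;x)$ be the value at $(x,x)$ of the kernel of $1_{(-\infty,\rho^2]}(H(V))$.

\begin{conjecture}[Parnovski--Shterenberg \cite{PS16}]\label{conj}
For every real $V\in C_b^\infty(\R^d)$ there is a complete expansion $\mc N(\rho;x)\sim\sum_{k\ge0}f_k(x)\rho^{d-2k}$, where $f_0>0$ is the Weyl constant.
\end{conjecture}

The conjecture holds for compactly supported potentials \cite{PoSh,Va}, for periodic and many almost periodic potentials \cite{PS16}, and for $d=1$ \cite{GPS}. It is observed in \cite[Remark 1.3]{GPS} that it forces superpolynomial decay of the gaps. That decay is a much weaker assertion than the conjecture. The expansion at a point is sensitive to the return of a polynomially small part of one wave, whereas a gap requires every wave of the given energy to be stopped, wherever it starts and in whichever direction it travels. Theorem~\ref{t:main} shows that even the weaker assertion is false.

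High energy gaps are hard to produce when $d\ge2$. There are none for smooth periodic potentials \cite{Pa}, or for planar limit-periodic potentials with sufficiently fast periodic approximation \cite{KL}. The closest earlier result is due to Damanik, Fillman and Gorodetski \cite{DFG}, who found continuous limit-periodic potentials $\sum_jW(x_j)$ with Cantor spectrum. Separation of variables cannot give Theorem~\ref{t:main}: if $W\in C_b^\infty$, such gaps are $\Oi$ by \cite{GPS}. Ammari, Gao and Qiu \cite{AGQ} recently obtained infinitely many gaps for periodic divergence form operators with measurable coefficients, by surrounding each cell with a rapidly oscillating insulating layer. We also use walls, but we have to make them out of a small potential of low frequency.

\subsection{New methods}

To reflect a wave of momentum $\rho$ directly one needs frequencies of order $\rho$, and there a smooth potential has size $\Oi$. For $d\ge2$, however, the sphere $|\xi|=\rho$ is connected, so a particular wave can be turned around by many small resonant deflections. The problem is to treat all waves at once. Moreover, this must be done in a general periodic background, because the potential that opened the previous gaps cannot be removed.

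\subsubsection{Resonators}
We choose a net of Bloch waves covering the sphere and link neighbouring waves by weak gratings. This traps a lattice of almost exact eigenfunctions $\psi_n$. Each of them contains all directions, so a low frequency potential can couple it to any wave of the same energy.

\subsubsection{Networks}
At resonance a weak coupling has a strong effect. This is Feshbach's mechanism \cite{Fe}, and resonators are a familiar source of gaps on graphs and in perforated domains \cite{SA,KK}. We show that a very small smooth potential can couple the $\psi_n$ to one another, and to the surrounding waves, so as to simulate any sufficiently sparse linear network. The wiring is an analogue of minor embedding in quantum annealing \cite{Ch}.

\subsubsection{Walls and mirrors}
A wall that stops every wave has too large a rank to be simulated. A wall that stops only waves whose last quasimomentum lies in a narrow window can be simulated. We use one grid of walls for each window. This leaves finitely many one dimensional channels per period, and we close them by Bragg reflection.

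\subsection{Strategy of the proof}

The proof has four steps. We construct the net and prove two estimates for it. We construct the resonators, with a parameter that moves all other states of nearby energy but leaves the resonators at resonance. Using this parameter, we show that $3d+1$ linear functionals per period cell control all those states, and that networks attached to these functionals can be simulated. Finally we design a network with a gap. Every step loses only a power of $\rho$.

\subsection{Formulation of results}

The main result is the following quantitative gap opening theorem.

\begin{theorem}\label{t:open}
Let $d\ge2$. There is $K=K(d)$ with the following property. Let $V_0$ be a real $\ell_0\Z^d$-periodic trigonometric polynomial. For all sufficiently large $\rho$ there is a real, smooth, $\ell\Z^d$-periodic function $W$, with $\ell\in\ell_0\mathbb N$ and $\ell\le\rho^K$, such that
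\[
\dist\big(\rho^2,\spec H(V_0+W)\big)>\rho^{-K},\qquad \|W\|_{C^k}\le C_k\rho^{-1}\quad(k\ge0).
\]
The constants $C_k$ do not depend on $\rho$.
\end{theorem}

Let $\mathrm{LP}^\infty$ be the closure in $C_b^\infty(\R^d)$ of the real trigonometric polynomials with period lattices $\ell\Z^d$, $\ell\in\mathbb N$. It is a Fr\'echet space.

\begin{theorem}\label{t:generic}
Let $d\ge2$. For all $V$ in a dense $G_\delta$ subset of $\mathrm{LP}^\infty$, \eqref{e:gaps} holds with $K=K(d)$ along some sequence $\rho_n\to\infty$.
\end{theorem}

\begin{corollary}\label{c:conj}
For these $V$, the expansion in Conjecture~\ref{conj} fails at every $x\in\R^d$. The corresponding expansion of the integrated density of states fails as well.
\end{corollary}

\subsection*{Outline of the paper}
Sections~\ref{s:not} and~\ref{s:abs} contain notation and abstract lemmas. The four steps occupy Sections~\ref{s:net}--\ref{s:gap}. Section~\ref{s:cons} deduces the remaining results from Theorem~\ref{t:open}.

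\section{Basic notation}\label{s:not}

\subsection{Operators}
Fix $d\ge2$ and $V_0$ as in Theorem~\ref{t:open}. Put $\Gamma=2\pi\ell_0^{-1}\Z^d$, $D=-\ii\nabla$ and $H_0=H(V_0)$. The operator $H_0(k)=(D+k)^2+V_0$ acts on periodic functions with the mean square norm. It has $O(\rho^d)$ eigenvalues below $2\rho^2$, and they are Lipschitz in $k$ with constant $O(\rho)$. Hats denote Fourier coefficients or the unitary Fourier transform, and $f\otimes f$ is the operator $v\mapsto\la v,f\ra f$.

\subsection{Conventions on large parameters}
An integer $M\ge10$, depending only on $d$, will be fixed at the end of the proof. We take $\rho$ large depending on $V_0$ and $M$, and constants may depend on these data. Exponents are tracked more carefully:
\begin{itemize}
\item $\rho^C$ is a power of $\rho$ whose exponent depends only on $d$;
\item $\rho^*$ is a power of $\rho$ whose exponent depends only on $d$ and $M$;
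\item $P$ is a power of $1/h$ whose exponent depends only on $d$.
\end{itemize}
All three may change from line to line. Here $1/h\in\ell_0\mathbb N$ is comparable to a power of $\rho$, chosen so that each of the finitely many powers $\rho^*$ below is at most $h^{-1/10}$. This is not circular, because $h$ enters those bounds only through $\log(1/h)$. In particular $\Oi=O(h^\infty)$.

Periodic objects constructed below have periods at most $P$. A real function $W$ is \emph{gentle} if $\|W\|_{C^k}\le C_kP$ for all $k$, with $P$ independent of $k$.

\section{Abstract technical estimates}\label{s:abs}

We consider Hermitian forms in $(u,z)\in L^2\oplus\ell^2$ that differ from $\|\nabla u\|^2$ by a form of norm at most $P$. Such a form, or its operator, is \emph{gapped} if the operator has an inverse of norm at most $P$. This property survives sufficiently small polynomial perturbations. It also survives substitutions that preserve the domain and have, with their inverses, norm at most $P$.

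\begin{lemma}\label{l:moves}
Let $q$ be gapped, and let $\mathsf L=(\mathsf L_i)$ be a linear map of norm at most $P$ from its variables to $\ell^2$. Each of the following operations gives a gapped form.
\begin{enumerate}
\item[(a)] Replace a term $\sum\varsigma_i|\mathsf L_i|^2$, $\varsigma_i=\pm1$, by $\sum(2\re\bar z_i\mathsf L_i-\varsigma_i|z_i|^2)$, with new variables $z_i$.
\item[(b)] Substitute new variables $z_i$ for $\mathsf L_i$ in the bounded part of $q$, and add $2\re\sum\bar c_i(\mathsf L_i-z_i)$. We call $z_i$ a \emph{copy} of $\mathsf L_i$, and the new variable $c_i$ its \emph{multiplier}.
\item[(c)] Suppose each scalar variable $z$ occurs in at most $P$ terms. Replace it by variables $z_n$ at the vertices of a connected graph of size at most $P$, use one of them in each occurrence of $z$, and add $\Lambda\sum_{n\sim n'}|z_n-z_{n'}|^2$, where $\Lambda$ is a large power of $1/h$.
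\end{enumerate}
\end{lemma}

\begin{proof}
In (a), complete the square. In (b), the substitution changes $q$ by $2\re\la\mathsf L-z,\mathsf L'\ra$ with $\|\mathsf L'\|\le P$. In the variables $z'=\mathsf L-z$, $c'=c+\mathsf L'$ the new form is $q+2\re\la z',c'\ra$. In (c), the new form equals $q$ on vectors that are constant on each graph. On vectors of mean zero on each graph it is at least $\Lambda/P-P$. The Schur complement is therefore $q+O(P/\Lambda)$.
\end{proof}

The next lemma is a version of the estimates of Wegner and Minami \cite{We,Mi,CGK}.

\begin{lemma}\label{l:minami}
Let $\mathsf a$ be self-adjoint with compact resolvent. Let $g_1,\dots,g_N$ satisfy $N,\|g_i\|\le P$ and
$\|v\|\le P(\|\mathsf av\|+\sum|\la v,g_i\ra|)$.
Let $s_i$ be independent and uniform in $[0,1]$. For $J\le d+1$, the probability that $\mathsf a_s=\mathsf a+\sum s_ig_i\otimes g_i$ has at least $J$ eigenvalues in $[-\eta,\eta]$ is at most $(P\eta)^J$.
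\end{lemma}

\begin{proof}
We may assume $\eta\le1/P$. On the span $\mc V$ of $J$ such eigenvectors, the map $v\mapsto(\la v,g_i\ra)_i$ is bounded below by $1/P$. By the Cauchy--Binet formula, some set $I$ of $J$ coordinates gives an isomorphism $\mc V\to\mathbb C^I$ with inverse bounded by $P$. Fix $I$ and the $s_i$ with $i\notin I$, and suppose this happens for both $s$ and $s'$. For $i\in I$, take $v\in\mc V$ and $v'\in\mc V'$ corresponding to the $i$th unit vector. Then
$s_i-s_i'=\la\mathsf a_sv,v'\ra-\la v,\mathsf a_{s'}v'\ra=O(P\eta)$.
So the conditional probability is at most $(P\eta)^J$. Now sum over $I$.
\end{proof}

We also use the matrix Bernstein inequality \cite[Theorem 1.4]{Tr}. If $Z_i$ are independent centred Hermitian $N\times N$ matrices with $\|Z_i\|\le\theta$ and $\|\sum\mathbb EZ_i^2\|\le\theta$, then
\begin{equation}\label{e:bern}
\mathbb P\big(\|\textstyle\sum Z_i\|\ge t\big)\le2Ne^{-t^2/(3\theta)},\qquad0<t\le1.
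\end{equation}

\section{A generic net of Bloch waves}\label{s:net}

\subsection{Bloch waves}
Put $R=\log^2\rho$ and $\Theta=R^{d+4}$. Call $\xi$ \emph{regular} if $|\xi|<2\rho$ and $|\xi\cdot\gamma|>R^3$ for all $\gamma\in\Gamma$ with $0<|\gamma|\le R$.

For regular $\xi$, compress $H_0(\xi)-|\xi|^2$ to the frequencies $|\gamma|\le R$. The kinetic entries $2\xi\cdot\gamma+|\gamma|^2$, $\gamma\ne0$, have modulus at least $R^3$ and gradient $O(R)$. The operator $V_0$ is bounded, also in the norm with weight $e^{|\gamma|}$. A Neumann series therefore gives exactly one bounded eigenvalue $\lambda(\xi)-|\xi|^2$, with a normalised eigenfunction $p_\xi$ such that $p_{-\xi}=\bar p_\xi$ and
\begin{equation}\label{e:bloch}
|\hat p_\xi(\gamma)-\delta_{\gamma0}|\le CR^{-3}e^{-|\gamma|},\qquad(H_0(\xi)-\lambda(\xi))p_\xi=\Oi.
\end{equation}
The first two $\xi$-derivatives of $\lambda(\xi)-|\xi|^2$ and of $p_\xi$ are $O(1)$, and $\nabla\lambda=2\la(D+\xi)p_\xi,p_\xi\ra$.

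\subsection{The net}
Let $m=m(d)$ be a large integer and $\Theta'=C_dm^{1/(d-1)}\Theta$. Choose a maximal $\Theta'$-separated subset of the sphere $|\xi|=\rho$ that is symmetric under $\xi\mapsto-\xi$. Its elements are \emph{sites}, and two sites are adjacent if their distance is at most $3\Theta'$. Since $d\ge2$, this graph is connected. Its degrees are less than some $w_0=w_0(d)\ge2$.

The elements $a\in\{0,1\}^d$ are \emph{colours}. Within distance $\Theta'/4$ of each site, choose on the sphere a \emph{cluster} of $m$ points of each colour. We require the points to be $2\Theta$-separated, to have regular $10$-neighbourhoods, and to be symmetric in each colour. This is possible because we need only avoid $O(R^d)$ bands of width $O(R^3)$. Index the points by $j$, and let $\bar j$ be the antipode of $j$.

Write $i\sim j$ if $i\ne j$ have the same colour and equal or adjacent sites. Each colour is then a connected graph containing triangles. Give an edge the weight $w_{ij}=1/m$ if its sites differ, and $(w_0-\deg)/(m-1)$ if it lies at one site of degree $\deg$. Thus
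\[
\textstyle\sum_jw_{ij}=w_0,\qquad 1/m\le w_{ij}\le C_d/m\quad(i\sim j).
\]
Sums of net points are treated formally, subject only to $\xi_{\bar j}=-\xi_j$.

\begin{lemma}\label{l:net}
Let $1/\delta$ be a sufficiently large power $\rho^*$. There is $E\in[\rho^2,\rho^2+\rho^{-1}]$, and the points can be moved by at most $2$ to positions $\xi_j=-\xi_{\bar j}\in\pi h\Z^d$ with $\lambda(\xi_j)=E+O(\rho h)$, so that the following holds with
$\mc F=\{k:\dist(E,\spec H_0(k))\le\delta\}$.
\begin{enumerate}
\item[(i)] $\|(H_0(\xi_j)+3p_{\xi_j}\otimes p_{\xi_j}-E)^{-1}\|\le1/\delta$.
\item[(ii)] Let $\zeta$ be a formally non-zero sum of at most $2M+4$ net points. Then $\dist(\zeta,\Gamma)\ge\delta$. If $\zeta$ is not formally a multiple of one point, then $\zeta\notin\mc F$.
\item[(iii)] For every $k\in\R^d$ there is a set $Z(k)$ of at most $4d$ indices such that, if $k+\xi_i-\xi_j\in\mc F$ and $i\ne j,\bar j$, then $i\in Z(k)$ or $j\in Z(k)$.
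\end{enumerate}
\end{lemma}

\begin{proof}
Choose $E$ uniformly. Independently for each antipodal pair, choose a direction uniformly within angle $1/\rho$ of the original one, and take the point in that direction where $\lambda=E$. We obtain (i)--(iii) with $2\delta$ in place of $\delta$. Rounding to $\pi h\Z^d$ is then harmless.

For (i) we compare radial velocities, an idea familiar from work on the Bethe--Sommerfeld conjecture \cite{Pa}. Let $\xi=t\omega$ with $\omega$ fixed. Let $v$ be a normalised eigenfunction of $H_0(\xi)+3p_\xi\otimes p_\xi-\lambda(\xi)$ with eigenvalue $\nu\in[-1,1]$. Then $\la v,p_\xi\ra=\Oi$ and $((D+\xi)^2-|\xi|^2)v=O(1)$. By regularity, the frequencies $|\gamma|\le R$ carry only $O(R^{-3})$ of the norm of $v$, so $\|Dv\|^2\ge R^2/2$. Apply the identity
$2\xi\cdot(D+\xi)=(D+\xi)^2+|\xi|^2-D^2$
to both $v$ and $p_\xi$. It gives $t\nu'(t)=-\|Dv\|^2+O(1)\le-1$. Each of the $O(\rho^d)$ relevant eigenvalues therefore lies in $[-2\delta,2\delta]$ for a set of $t$ of measure $O(\rho\delta)$. So (i) fails with probability at most $\rho^C\delta$.

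Let $\mc F'$ be $\mc F$ with $3\delta$ in place of $\delta$. By Fubini's theorem, $|\mc F'/\Gamma|\le\rho^C\delta$ with probability at least $9/10$. Fix such an $E$. Each $\xi_j$ has bounded density on a patch of $\{\lambda=E\}$, on which the normal varies by $O(1/\rho)$. For $i\ne j,\bar j$, the normal lines of the two patches make an angle at least $c\Theta/\rho$. Freeze all coordinates on the second patch except the one most transversal to the first. For non-zero integers $n_i,n_j$, the sum $n_i\xi_i+n_j\xi_j$ is then an injective function of the remaining $d$ coordinates, with Jacobian at least $1/\rho$. So it lies in a given translate of $\mc F'$ with probability at most $\rho^C\delta$. The same bound holds for the probability that a non-zero sum lies within $2\delta$ of $\Gamma$. There are $\rho^*$ sums, which proves (ii).

Finally, take $k$ in a grid of $(C\rho/\delta)^d$ points of $\R^d/\Gamma$, and take $d+1$ pairs $(i,j)$ whose indices are all distinct up to antipodes. The events $k+\xi_i-\xi_j\in\mc F'$ are independent. So they all occur, for some grid point and some choice of pairs, with probability at most $\rho^C\delta^{-d}\delta^{d+1}$. Outside this event, for every $k$ a maximal family of such disjoint pairs with $k+\xi_i-\xi_j\in\mc F$ has at most $d$ members. Let $Z(k)$ consist of their indices and the antipodes of these.
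\end{proof}

Put
\[
u_j=e^{\ii\xi_j\cdot x}p_{\xi_j},\qquad v_j=\nabla\lambda(\xi_j),\qquad\Psi_a=\sum_{j\text{ of colour }a}u_j,\qquad\tau_{ij}=\la p_{\xi_j},p_{\xi_i}\ra=1+o(1).
\]
The functions $\Psi_a$ are real. Let $z$ be a matrix supported on pairs with $0<|\xi_i-\xi_j|\le4\Theta'$, such that $z_{ji}=z_{\bar i\bar j}=\bar z_{ij}$. Define the real \emph{grating}
\[
X[z]=\frac12\sum_{i,j}z_{ij}\tau_{ij}^{-1}e^{\ii(\xi_i-\xi_j)\cdot x}.
\]
The pairs $(i,j)$ and $(\bar j,\bar i)$ give equal terms. By Lemma~\ref{l:net}(ii),
\begin{equation}\label{e:mean}
X[z]u_j\bar u_i\ \text{ has mean }z_{ij},\text{ and its non-zero frequencies have length at least }\delta.
\end{equation}

\subsection{Two estimates near the Fermi surface}
Let $\sigma=\delta^2$ and $\mc P=1_{[-\sigma,\sigma]}(H_0-E)$. For $u\in L^2$ define
\begin{equation}\label{e:fj}
\tilde u(\xi)=\sum_\gamma\hat u(\xi+\gamma)\overline{\hat p_\xi(\gamma)},\qquad\hat f_j(q)=1_{|q|\le\sigma}\,\tilde u(\xi_j+q).
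\end{equation}
Let $u'$ be obtained from $u$ by setting $\hat u=0$ on the disjoint balls $B(\xi_j+\gamma,\sigma)$. Let $\mc S$ be the set $\{\xi\in\mc F:||\xi|^2-\rho^2|\le R^3\}$, from which we remove those points $\xi_j+q$, $|q|\le1$, for which $|q|\le\sigma$ or $|\lambda(\xi_j+q)-E|>2\sigma$.

\begin{lemma}\label{l:shell}
If $u=\mc Pu$, then $\supp\hat u'\subset\mc F$ and
\begin{equation}\label{e:decomp}
u=\sum_jf_ju_j+u'+O(\sigma)\|u\|,\qquad\|\hat u'\|_{L^2(\R^d\setminus\mc S)}\le CR^{-3}\|u'\|.
\end{equation}
For every $q\in\R^d$, each cluster has at most $\varepsilon_mm$ indices $j$ with $\xi_j+q\in\mc S$, where $\varepsilon_m=C_dm^{-1/(d-1)}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:net}(i), for $|q|\le\sigma$ the Bloch component of $u$ at $\xi_j+q$ is a multiple of $p_{\xi_j+q}$, up to $\Oi$. This gives the decomposition. The bound $\|(|\xi|^2-\rho^2)\hat u'\|\le C\|u'\|$ controls $\hat u'$ where $||\xi|^2-\rho^2|>R^3$. On the union of the balls $B(\xi_j,1)$, the difference $\hat u'-\tilde u'$ has norm $O(R^{-3})\|u'\|$ by \eqref{e:bloch}. Where $|\lambda-E|>2\sigma$ we have $\tilde u'=\Oi\|u'\|$. This proves \eqref{e:decomp}.

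Suppose $\xi_j+q\in\mc S$, so that $|q|>\sigma$. If $|q|\le1$, then $|\lambda(\xi_j+q)-\lambda(\xi_j)|\le3\sigma$, whence $|\xi_j\cdot q|\le C|q|$. If $|q|>1$, then $|2\xi_j\cdot q+|q|^2|\le2R^3$. In both cases $\xi_j$ is within $O(R^3)\ll\Theta$ of a $(d-2)$-sphere, or a point, determined by $q$. A ball of radius $\Theta'$ contains at most $C_d(\Theta'/\Theta)^{d-2}$ such $\Theta$-separated points.
\end{proof}

\begin{proposition}\label{p:two}
Put $\mc E(u)^2=\|u'\|^2+\sum_{i\sim j}\|f_i-f_j\|^2$. For $u=\mc Pu$,
\begin{equation}\label{e:positive}
\la(w_0-X[w])u,u\ra\ge(2m)^{-1}\mc E(u)^2-\rho^C\sigma\|u\|^2.
\end{equation}
For every colour $a$ and every $u\in H^2$,
\begin{equation}\label{e:observe}
\|u\|\le\rho^*\big(\|(H_0-E)u\|+\|1_{|D|\le5\Theta'}(\Psi_au)\|\big).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{e:mean}, the function $\sum f_ju_j$ contributes $\frac12\sum w_{ij}\|f_i-f_j\|^2$ to the left side of \eqref{e:positive}. Its cross term with $u'$ vanishes, because each sum $\xi_l+\xi_i-\xi_j$ with $i\sim j$ is a net point or lies outside $\mc F$.

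Fix $\xi$. By Lemma~\ref{l:net}(iii), at most $C_dm$ edges satisfy $\xi+\xi_i-\xi_j\in\mc F$. At most $C_d\varepsilon_mm$ of them satisfy $\xi+\xi_i-\xi_j\in\mc S$: apply Lemma~\ref{l:shell} with $q=\xi-\xi_j$ if $j\in Z(\xi)$, and with $q=\xi+\xi_i$ if $i\in Z(\xi)$. Schur's test gives
\[
\|1_{\mc F}(D)X[w]1_{\mc F}(D)\|\le C_d,\qquad\|1_{\mc S}(D)X[w]1_{\mc S}(D)\|\le C_d\varepsilon_m.
\]
For large $m$, \eqref{e:decomp} now yields $\la X[w]u',u'\ra\le\|u'\|^2$. This proves \eqref{e:positive}.

In \eqref{e:observe} we may assume $u=\mc Pu$. Denote the last norm there by $\mc O(u)$. We have
\begin{equation}\label{e:product}
\widehat{\Psi_au}(\theta)=\sum_{l\text{ of colour }a}\ \sum_\gamma\overline{\hat p_{\xi_l}(\gamma)}\,\hat u(\theta+\xi_l+\gamma).
\end{equation}
Let $j$ have colour $a$, let $0<|\xi_i-\xi_j|\le4\Theta'$, and take $|\theta-\xi_i+\xi_j|\le\sigma$. By Lemma~\ref{l:net}(ii), only $l=j$ and $l=\bar i$ can contribute. Hence $C(\mc O(u)+\sigma\|u\|)$ bounds $\|f_i+f_{\bar j}\|$ if $i$ has colour $a$, and bounds $\|f_i\|$ otherwise. In colour $a$ we therefore control $f_i-f_{i'}$ whenever $i,i'$ have a common neighbour. Any two vertices are joined by a walk of even length, so we control all differences, and then each $f_i$. Thus
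\begin{equation}\label{e:netpart}
\|u-u'\|\le\rho^C(\mc O(u)+\sigma\|u\|).
\end{equation}

Let $\Omega$ be the set of $|\theta|\le2\Theta'$ such that $\theta+\xi_l$ lies in $\mc F$ for at most $4d+2$ indices $l$ of colour $a$, and in $\mc S$ for exactly one. We claim that each $\xi\in\mc S$ has the form $\theta+\xi_j$ with $\theta\in\Omega$ and $j$ of colour $a$. In the cluster of colour $a$ at the nearest site, choose $j$ such that
\[
j\notin Z(\xi),\qquad|\xi-\xi_j|\ge\Theta/3,\qquad\xi+\xi_l-\xi_j\notin\mc S\quad\text{for all }l\in Z(\xi).
\]
These conditions exclude at most $4d+1+4d\varepsilon_mm<m$ indices. With $\theta=\xi-\xi_j$, we have $\theta+\xi_l\in\mc F$ only for $l\in Z(\xi)\cup\{j,\bar j\}$. Also $\theta+\xi_{\bar j}\notin\mc S$, since $|\theta-\xi_j|^2+|\xi|^2=2|\xi_j|^2+2|\theta|^2$. This proves the claim.

Now use \eqref{e:product} for $u'$ on $\Omega$. The sum $\sum_l(1_{\mc S}\hat u')(\theta+\xi_l)$ has a single term at each point, so its norm is at least $\|1_{\mc S}\hat u'\|$. In the remainder, at most $4d+2$ indices $l$ contribute at each point, and the balls $B(\xi_l,2\Theta')$ have bounded overlap. So the remainder is $O(R^{-3})\|u'\|$, by \eqref{e:bloch} and \eqref{e:decomp}. Thus $\|u'\|\le2\mc O(u')\le2\mc O(u)+\rho^C\|u-u'\|$. Together with \eqref{e:netpart}, this proves \eqref{e:observe}.
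\end{proof}

\section{A lattice of resonators}\label{s:res}

\subsection{Construction}
The points $n\in\Z^d$ are \emph{nodes}. The node $n$ sits at $x=n/h$ and has colour $n\bmod2$. Nodes are adjacent if $|n-n'|_\infty=1$.

Let $\vartheta$ be smooth, even, $2$-periodic and non-decreasing on $[0,1]$, equal to $0$ on $[0,0.6]$ and to $1$ on $[0.8,1]$. Let $\chi\in C_c^\infty((-0.9,0.9)^d)$ equal $1$ on $[-0.8,0.8]^d$. Put
\[
\vartheta_a(y)=2M\log(1/h)\sum_{\nu=1}^d\vartheta(y_\nu-a_\nu),\qquad\alpha=\chi e^{-\vartheta_0},\qquad c_0=\Big(Nh^{-d}\int\alpha^2\Big)^{-1/2},
\]
where $N$ is the number of net points of one colour.

\begin{proposition}\label{p:res}
There are a real $2h^{-1}\Z^d$-periodic potential $V_1$, with $\|V_1\|_{C^k}\le C_kh^{1/2}$, and a correspondingly periodic family of real functions
\[
\psi_n=c_0\,\alpha(hx-n)\big(\Psi_{n\bmod2}+O(h\rho^*)_{L^\infty}\big),
\]
both polynomial in a parameter $s\in[0,1]$, with the following properties. Put $B=H_0+V_1-E$, and let $\psi:\ell^2(\Z^d)\to L^2$ have columns $\psi_n$.
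\begin{enumerate}
\item[(i)] $B\psi=O(h^M)$, $\psi^*\psi=1+O(h\rho^*)$ and $\partial_s\psi=O(1)$.
\item[(ii)] $V_1=h(sw_0+X[z(hx)])+O(h^2\rho^*)$ and $\partial_sV_1=h(w_0-X[w])+O(h^2\rho^*)$. Here $z(y)$ is supported on edges, each of its derivatives is $O(\rho^C)$, and for $i$ of colour $a$,
\begin{equation}\label{e:row}
sw_0+\sum_jz_{ij}=-\ii v_i\cdot\nabla\vartheta_a-h^{-1}(\lambda(\xi_i)-E).
\end{equation}
\item[(iii)] Let $\mc D$ be a periodic real symmetric matrix, supported on $|n-n'|_\infty\le1$, with $\|\mc D\|\le P$. Then $\mc D=\psi^*W\psi$ for a gentle periodic $W$.
\end{enumerate}
\end{proposition}

\begin{proof}
First, if $r_{\bar i}=\bar r_i$, the system $\sum_jz_{ij}=r_i$ has a solution on the edges, with the symmetries required of a grating. It can be taken real-linear in $r$ and bounded by $\rho^C|r|$. Indeed, alternating values $\pm\frac12$ along an odd closed walk give the unit vector at its base point. Values $\pm\ii$ along a path from $i$ to $\bar i$ give $\ii(\delta_i-\delta_{\bar i})$. Add such solutions and symmetrise. This is where the connectedness of the sphere is essential.

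We seek $V_1=hsw_0+\sum_{r=1}^Mh^rX[z^{(r)}(hx)]$, and for each colour an approximate null solution
\[
e^{-\vartheta_a(hx)}\Big(\Psi_a+\sum_{r=1}^Mh^r\phi_{a,r}(x,hx)\Big).
\]
On the bracket, $D$ acts as $D_x+h(D_y+\ii\nabla\vartheta_a)$. We count $\lambda(\xi_j)-E$ as a term of order $h$. The equation at order $h^r$ is
\begin{equation}\label{e:order}
(H_0-E)\phi_{a,r}+X[z^{(r)}]\Psi_a=F_{a,r},
\end{equation}
where $F_{a,r}$ is real and known from the previous orders. Inductively, $F_{a,r}$ is a sum of terms $e^{\ii\zeta\cdot x}F_\zeta(x,y)$, with $F_\zeta$ smooth, $\ell_0$-periodic in $x$ and $2$-periodic in $y$. Each $\zeta$ is a net point of colour $a$ plus at most $r$ edge differences.

Since $|\zeta|=\rho+O(\Theta')$, such a sum is a multiple of one net point only if it is itself a net point, and by parity that point has colour $a$. By \eqref{e:mean} and the first paragraph, we can choose $z^{(r)}(y)$ so that both sides of \eqref{e:order} have the same components along the $u_i$. This is done for all colours at once: gratings of other colours, multiplied by $\Psi_a$, produce no net points. Lemma~\ref{l:net}(i),(ii) then gives a real solution $\phi_{a,r}$, up to $\Oi$.

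By elliptic regularity, each step costs a factor $\rho^*$ in the supremum norm. Derivatives in $y$ cost only logarithms. The final error is therefore $O(h^{M+1}\rho^*)$. Multiply by $c_0\chi(hx-n)$ to obtain $\psi_n$. As $e^{-\vartheta_0}\le h^{2M}$ on $\supp\nabla\chi$, we get $B\psi=O(h^M)$. Integration by parts and Lemma~\ref{l:net}(ii) give the formula for $\psi^*\psi$. At first order the solvability condition is \eqref{e:row}, and we choose $z^{(1)}=z^0-sw$ with $z^0$ independent of $s$. This proves (i) and (ii).

For (iii), choose a bounded bump $b_n$, smooth on the scale $1/h$ and supported in $|hx-n|_\infty<0.1$, with $\int b_n\psi_n^2=1$. All other $\psi_{n'}$ vanish on its support. For adjacent $n,n'$, take net points $i,j$ of their two colours at one site. Let $z$ equal $1$ at $(i,j)$ and at the three symmetric entries, and $0$ elsewhere. The mean of $X[z]\Psi_a\Psi_{a'}$ is $2$ for this pair of colours and $0$ for any other pair. Multiply $X[z]$ by a normalised bump supported within $0.05/h$ of the midpoint of the two nodes. The resulting potential has matrix element $1$ for the pair $\{n,n'\}$, and $O(h\rho^*)$ for the boundedly many other pairs that meet it. A Neumann series in $\ell^\infty$ finishes the proof.
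\end{proof}

\subsection{Monotonicity}
From now on, $A:=B+\psi\psi^*$. The added term moves the resonators away from zero. The next proposition shows that all states which remain near zero move with $s$.

\begin{proposition}\label{p:mono}
If $\|u\|=1$ and $\|Au\|\le h^3$, then $\la(\partial_sA)u,u\ra\ge h^2$.
\end{proposition}

\begin{proof}
Applying $\psi^*$ gives $\psi^*u=O(h^3)$, hence $Bu=O(h^3)$ and $u=\mc Pu+O(h\rho^*)$. So the decomposition in \eqref{e:decomp} and the bound \eqref{e:positive} hold for $u$. By Proposition~\ref{p:res}(i),(ii), it suffices to prove $\mc E(u)\ge\rho^{-C}$.

Write $\varepsilon$ for any bound of the form $\rho^C(\mc E(u)+\sigma)$. Take the coefficients \eqref{e:fj} of the equation $Bu=O(h^3)$. The frequencies of $z(hx)$ are at most $\sigma$, up to $\Oi$, so \eqref{e:mean} gives
\[
h^{-1}(\lambda(\xi_j+D)-E)f_j+1_{|D|\le\sigma}\Big(sw_0f_j+\sum_iz_{ji}(hx)f_i\Big)=O(\varepsilon)_{L^2}.
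\]
Fix a colour $a$, and let $f$ be one of its functions $f_j$. All the others equal $f+O(\varepsilon)$. We work in the variable $y=hx$, keeping the measure $dx$. For $|h\eta|\le\sigma$ we have $h^{-1}(\lambda(\xi_j+h\eta)-\lambda(\xi_j))=v_j\cdot\eta+O(\sigma|\eta|)$. Using \eqref{e:row}, we obtain $v_j\cdot(\nabla_y+\nabla\vartheta_a)f=O(\varepsilon)$ in $H^{-1}_y$. The directions of the $v_j$ fill the sphere up to $o(1)$. Hence
\[
(\nabla_y+\nabla\vartheta_a)f=O(\varepsilon)_{H_y^{-1}}.
\]
Let $f^\flat=\chi(D_y/\rho)f$. Since $\|\vartheta_a\|_{C^2}=O(\log\rho)$, the last estimate implies
\[
\|f-f^\flat\|+\|(\nabla_y+\nabla\vartheta_a)f^\flat\|\le\varepsilon+C\rho^{-1}(\log\rho)\|f\|.
\]

If a weight $\mu$ on $[-1,1]$ is non-increasing in $|y|$, the Cauchy--Schwarz inequality gives $\int|F-F(0)|^2\mu\le\int|F'|^2\mu$. By tensorisation, $e^{-2\vartheta_a}$ satisfies the Poincar\'e inequality with constant $1$ on each cube $n+[-1,1]^d$, $n\equiv a$. So $f$ is within $\varepsilon+o(1)\|f\|$ of its projection onto the functions $e^{-\vartheta_a}1_{n+[-1,1]^d}$.

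That projection is $O(\varepsilon)$, because $\la u,\psi_n\ra=c_0N\int f\,\alpha(hx-n)\,dx$ up to an error $O(\varepsilon)$ in $\ell^2$. Thus $\|f\|\le\varepsilon$ for every colour. It follows that $1=\|u\|\le\rho^C(\mc E(u)+\sigma)$, as required.
\end{proof}

\section{Simulating networks}\label{s:sim}

\subsection{Antennas}
Tile $\R^d$ by cubes of side $\ell_0/\lceil\ell_0\rho^2\rceil$. Their normalised indicator functions $e$ are called \emph{pixels}. If $Q$ is the projection onto their span, then, cube by cube,
\begin{equation}\label{e:poinc}
\|(1-Q)v\|\le\rho^{-2}\|\nabla v\|.
\end{equation}
With the bumps $b_n$ from the proof of Proposition~\ref{p:res}, put
\[
e'=e-\sum_n\la e,\psi_n\ra b_n\psi_n,\qquad\text{so that}\quad\psi^*e'=0.
\]
Let $x_e$ be the centre of $e$, and let $n(e)$ be a node nearest to $hx_e$, chosen periodically.

Let $Y$ be a periodic set of pixels at mutual distances at least $10d/h$. A node $n\ne n(e)$ with $|n-hx_e|_\infty<1$ for some $e\in Y$ is \emph{dead}. All other nodes are \emph{live}. The node $n(e)$ and the dead nodes belonging to $e$ are vertices of one unit cube.

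\begin{proposition}\label{p:real}
Let $\mc D$ be a matrix as in Proposition~\ref{p:res}(iii), indexed by the live nodes. Suppose that
\begin{equation}\label{e:latticeform}
\la Au,u\ra+2\re\sum_{e\in Y}\bar c_{n(e)}\la u,e'\ra+\la\mc Dc,c\ra
\end{equation}
is gapped, and that $M$ is large in terms of the exponents in these hypotheses. Then $B+W$ is gapped for some real periodic $W$ with $\|W\|_{C^k}\le C_kh$.
\end{proposition}

\begin{proof}
Fix $e\in Y$, and let $n=n(e)$ have colour $a$. For $\Lambda\ge1/h$ put
\[
\tilde\psi_n=\psi_n-\Lambda^{-1}\sum\nolimits'\la e,\psi_{n'}\ra\psi_{n'},
\]
where $\sum'$ runs over the dead nodes of $e$. On the cube $|x-x_e|_\infty\le0.05/h$ we have $c_0^{-1}\tilde\psi_n=\Psi_a+O(h\rho^*)$.

By \eqref{e:observe} and duality, every real $f\in L^2$ can be written as $(H_0-E)\phi+W\Psi_a$. Here $\phi$ and $W$ are real, $\|\phi\|_{H^2}+\|W\|\le\rho^*\|f\|$, and $W$ has frequencies at most $5\Theta'$. Suppose $f$ is supported well inside the cube. Multiply $\phi$ and $c_0^{-1}W$ by a cutoff on the scale $1/h$ that equals $1$ on $\supp f$. This solves $B\phi+W\tilde\psi_n=f$ with an error $O(h\rho^*)\|f\|$ of slightly larger support. Start with $f=e$ and repeat $2M$ times with nested cutoffs. We obtain $\phi_n$ and a gentle $W_e^0$, both supported in the cube and with bounds independent of $\Lambda$, such that
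$B\phi_n+W_e^0\tilde\psi_n=e+O(h^M)$.

Set $W_e=W_e^0-\la e,\psi_n\ra b_n+\Lambda\sum'b_{n'}$. Then
\begin{equation}\label{e:antenna}
B\phi_n+W_e\tilde\psi_n=e'+O(h^M),
\end{equation}
and $W_e\psi_{n'}=0$ for all other live nodes. Put $W_1=\sum_{e\in Y}W_e$. Fix $\Lambda\le P$ so large that the restriction $\mc L$ of $\psi^*W_1\psi$ to the dead nodes satisfies $\mc L\ge1$.

For live nodes not of the form $n(e)$, put $\tilde\psi_n=\psi_n$ and $\phi_n=0$. By Proposition~\ref{p:res}(iii), choose a gentle $W_2$ such that $\psi^*W_2\psi$ vanishes in the dead rows and columns, and on the live nodes equals $\mc D$ with the numbers $\la e',\phi_n\ra+\la W_1\phi_n,\tilde\psi_n\ra$, $n=n(e)$, subtracted from the diagonal. In the form of $B+\epsilon W_1+\epsilon^2W_2$, substitute
\[
u=v+\sum_{n\text{ live}}c_n(\epsilon^{-1}\tilde\psi_n+\phi_n)+\epsilon^{-1/2}\sum_{n\text{ dead}}\beta_n\psi_n,\qquad\psi^*v=0.
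\]
For small $\epsilon$ this is a bijection. By \eqref{e:antenna} and $\psi^*e'=0$, the result is
\[
\la Bv,v\ra+2\re\sum_{e\in Y}\bar c_{n(e)}\la v,e'\ra+\la\mc Dc,c\ra+\la\mc L\beta,\beta\ra+O(P\epsilon^{1/2}+P\epsilon^{-2}h^M).
\]
The first three terms are the restriction of \eqref{e:latticeform} to $\psi^*u=0$. They are gapped, since the range of $\psi$ decouples in \eqref{e:latticeform} up to $O(h^M)$. Take $1/\epsilon$ to be a large power of $1/h$, and then $M$ large.
\end{proof}

\subsection{A few ports see everything}
Let $N_0=\lceil h^{-10}\rceil$.

\begin{lemma}\label{l:sparse}
There are $s\in[0,1]$, a length $\ell\le P$ in $6N_0h^{-1}\mathbb N$, and an $\ell\Z^d$-periodic set $Y$ of pixels at mutual distances at least $N_0/h$, such that
$A^2+\sum_{e\in Y}e'\otimes e'\ge1/P$.
\end{lemma}

\begin{proof}
We first work on the torus of side $\ell$. Proposition~\ref{p:mono} applies to its eigenfunctions, after multiplication by wide cutoffs. For $\eta\le h^4$, each eigenvalue therefore lies in $[-\eta,\eta]$ for a set of $s$ of measure at most $2\eta h^{-2}$. So for some $s$, the projection $\Pi=1_{[-\eta,\eta]}(A)$ has $\tr\Pi\le P\eta\ell^d$. In this proof, $P$ is independent of $\eta$ and $\ell$ until they are chosen.

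For a unit vector $u=\Pi u$ we have $\la u,e'\ra=\la v,e\ra$, where $v=u-\sum\la u,b_n\psi_n\ra\psi_n$. Since $\psi^*u$ is small, $\|v\|\ge0.9$. Since $Bv=O(1)$, we have $\|\nabla v\|=O(\rho)$. By \eqref{e:poinc},
\[
\tfrac12\Pi\le\sum_{\text{all }e}\Pi e'\otimes\Pi e'\le C.
\]
Divide the torus into cubes of side $3N_0/h$. The map $e\mapsto e'$ is bounded and $\Pi$ is $2/h$-periodic, so $\sum\|\Pi e'\|^2\le P\eta$ over each cube.

Mark the pixels independently with probability $1/(2N_1)$, where $N_1\le P$ is the number of pixels within $N_0/h$ of a given one. Let $Y$ consist of the marked pixels with no other mark within that distance. Every pixel belongs to $Y$ with the same probability $\pi_0\ge1/(4N_1)$.

Within each of the $2^d$ parity classes of cubes, the contributions to $\sum_Y\Pi e'\otimes\Pi e'$ are independent. After centring, they satisfy the hypotheses of \eqref{e:bern} with $\theta=P\eta$. Choose $\eta$ so that $\pi_0^2/\theta\ge1/h$. Then, for any polynomial $\ell$, some $Y$ satisfies $\sum_Y\Pi e'\otimes\Pi e'\ge\frac14\pi_0\Pi$. Since $\|(1-\Pi)u\|\le\eta^{-1}\|Au\|$, the required bound holds on the torus with a constant independent of $\ell$.

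To pass to $\R^d$, use a quadratic partition of unity subordinate to cubes of side $\ell/2$. The commutator errors are $O(P/\ell)(\|u\|+\|Au\|)$, and they are absorbed when $\ell$ is a large power of $1/h$.
\end{proof}

Fix these $s$, $\ell$ and $Y$. The period cubes of side $\ell$ are \emph{cells}, indexed by $c\in\Z^d$.

\begin{lemma}\label{l:ports}
There are $\ell\Z^d$-periodic numbers $s_e\in[0,1]$ and $\gamma_{l,e}\in[-1,1]$, $1\le l\le3d+1$, with the following property. Put
\[
A_0=A+\sum_{e\in Y}s_e\,e'\otimes e',\qquad g_{c,l}=\sum_{e\in Y\cap c}\gamma_{l,e}e',
\]
and let $G$ have columns $g_{c,l}$. Then $A_0^2+GG^*\ge1/P$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:minami}, with $J=d+1$ and the interval $[-2\eta,2\eta]$, to the Bloch fibres of $A_0$ at a grid of $(P/\eta)^d$ quasimomenta. The total probability is at most $P\eta$. So for some $\eta=1/P$ and some choice of the $s_e$, every fibre has at most $d$ eigenvalues in $[-\eta,\eta]$.

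Let $\tau$ be small. Consider the vectors $(\la v,e'\ra)_{e\in Y\cap c}$, for one cell $c$, where $v$ is a unit vector in any fibre with $\|A_0v\|\le\eta\tau$. By Lemma~\ref{l:sparse} they have norm at least $1/P$. They are covered by $P\tau^{-3d}$ balls of radius $P\tau$: there are $d$ real parameters for the quasimomentum and $2d$ for the spectral subspace.

Choose the $\gamma_{l,e}$ independently and uniformly. The probability that all $3d+1$ functionals are at most $P\tau$ at the centre of a given ball is at most $(P\tau)^{3d+1}$. So for some $\tau=1/P$ and some choice of the $\gamma_{l,e}$, each of our vectors makes at least one functional exceed $\tau$. This is the assertion, fibre by fibre.
\end{proof}

\subsection{Networks}

\begin{definition}
A \emph{network} is a periodic form $\la A_0u,u\ra+\sum_cq_c$ in $u$ and a family of scalar variables, with the following structure. Each variable has a \emph{territory}, which is a connected set of at most $P$ cells. Each cell lies in at most $1/h$ territories. The form $q_c$ is real symmetric, with coefficients at most $P$, in the numbers $\la u,g_{c,l}\ra$ and the variables whose territories contain $c$.
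\end{definition}

\begin{proposition}\label{p:network}
If some network is gapped, then some form \eqref{e:latticeform} is gapped.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:moves}(b), introduce copies of the $\la u,g_{c,l}\ra$, and give them and their multipliers the territory $\{c\}$. Then introduce copies $z_e$ of the $\la u,e'\ra$, with multipliers $c_{n(e)}$. Now $u$ occurs only as in \eqref{e:latticeform}.

By Lemma~\ref{l:moves}(c), it suffices to represent the variables by disjoint connected sets of live nodes, with $c_{n(e)}$ represented by $\{n(e)\}$, so that interacting variables have adjacent sets. Unused live nodes get the diagonal entry $1$.

Divide the nodes into blocks of side $N_0$. Each block contains $O(1)$ of the nodes $n(e)$. Give each variable a straight segment of length $h^{-3}$ in every block of its territory, and give $z_e$ such a segment in the block of $n(e)$. We must join the segments of one variable in neighbouring blocks, and join interacting variables within a block. This requires $O(h^{-2})$ paths per block.

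Choose the segments and paths successively and periodically. Each path consists of $O(1)$ axis-parallel pieces, and the path from $n(e)$ leaves on the side opposite to the dead nodes. Each earlier piece forbids $O(1)$ values of a coordinate. So, apart from the prescribed contacts, the pieces can be kept $100$ nodes away from one another and from the dead nodes. The only exception is that for $d=2$ a horizontal piece may cross a vertical one. Reroute such a crossing through the two diagonals of a unit square; the two paths then share no node. Finally, add each path to the set of one of the variables it joins.
\end{proof}

\section{Opening the gap}\label{s:gap}

In this section distances are counted in cells. We write $c=(x',t)\in\Z^{d-1}\times\Z$, call $t$ vertical, and let $U$ be the translation by one cell in $t$. Let $P_0\ge\rho$ be an integer of the size of a power of $1/h$, large in terms of the bounds on $A_0$ and $G$ only, and larger than the number of pixels in a cell. Let $T_1$ be a large power of $P_0$, and put $L=4\lceil\rho\rceil T_1P_0^4$.

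\subsection{Walls}
Let $\kappa\in[0,\pi]\cap(\rho T_1)^{-1}\Z$. The hyperplanes $x'_\nu\in\kappa\rho T_1P_0^4+L\Z$, $1\le\nu\le d-1$, divide space into vertical \emph{columns}. The \emph{wall} $\mc W_\kappa$ consists of the cells within distance $P_0$ of these hyperplanes. Each cell is within $P_0^3$ of at most $d-1$ walls.

Fix $0\le\varphi\in C_c^\infty(-1,1)$ with $\int\varphi=4$. For a pixel $e$ in the layer $t=0$ of $\mc W_\kappa$, and $r\in\Z$, put
\[
f_{\kappa,e,r}=\rho^{-1}T_1^{-1/2}\sum_t\varphi\Big(\frac t{\rho T_1}\Big)e^{\ii\kappa t}U^{t+rT_1}e.
\]
The matrix elements of $\sum_r(f_{\kappa,e,r}\otimes f_{\kappa,e,r}+\bar f_{\kappa,e,r}\otimes\bar f_{\kappa,e,r})$ are Riemann sums, with step $1/\rho$, of smooth compactly supported functions. So this operator is within $\Oi$ of the $U$-invariant operator whose fibre at vertical quasimomentum $k\in[-\pi,\pi]$ is $\chi_\kappa(k)\,e\otimes e$, where
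\[
\chi_\kappa(k)=\sum_\pm\Big|\frac1{\rho T_1}\sum_t\varphi\Big(\frac t{\rho T_1}\Big)e^{\ii(\kappa\pm k)t}\Big|^2.
\]
We have $0\le\chi_\kappa\le C$, and $\chi_\kappa(k)\ge2$ if $||k|-\kappa|\le(\rho T_1)^{-1}$.

Define a real $U$-invariant operator $A_1$ by its fibres:
\[
A_1(k)=(A_0+G\mathsf sG^*)(k)+\sum_{\kappa,e}(\rho^3+s_{\kappa,e})\chi_\kappa(k)\,e\otimes e.
\]
Here $\mathsf s$ is diagonal and independent of $t$. Its entries and the $s_{\kappa,e}$ lie in $[0,1]$ and are $L$-periodic in $x'$.

\begin{lemma}\label{l:fermi}
These coefficients can be chosen so that the following holds for some power $P_1$ of $1/h$. There are points $k_j=-k_{-j}$, $j=\pm1,\dots,\pm j_0$ (possibly none), which are $P_1^{-1}$-separated modulo $2\pi$, such that, up to errors $\Oi$:
\begin{enumerate}
\item[(i)] $|A_1(k)|\ge P_1^{-1}\min(1,\dist(k,\{k_j\}))$.
\item[(ii)] For $|k-k_j|\le P_1^{-3}$, the operator $A_1(k)$ is a scalar $\nu_j(k)$ on the span of orthonormal functions $\mathsf u_{j,n}(k)$, $n\in\Z^{d-1}$, and has modulus at least $1/P_1$ on the orthogonal complement. These functions are $L\Z^{d-1}$-translates of one another, and each is supported in one column of a wall depending on $j$.
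\item[(iii)] $\nu_j(k_j)=0$, $|\nu_j'(k_j)|\ge1/P_1$ and $|\nu_j'|+|\nu_j''|+\|\partial_k\mathsf u_{j,n}\|\le P_1$. Moreover, $\nu_{-j}(-k)=\nu_j(k)$ and $\mathsf u_{-j,n}(-k)=\overline{\mathsf u_{j,n}(k)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_1(k',k)$ be the fibre with horizontal quasimomentum $k'$. By Lemma~\ref{l:ports}, Lemma~\ref{l:minami} applies to $A_1(0,k)$, with the columns of $G$ and the vectors $\chi_\kappa(k)^{1/2}e$ as the $g_i$. Use $J=2$ on a grid of $P/\eta$ values of $k$. For some $\eta=1/P$, with probability at least $3/4$, every $A_1(0,k)$ has at most one eigenvalue $\nu(k)$ in $[-\eta,\eta]$. Where $|\nu|\le\eta/2$, perturbation theory bounds $\nu'$, $\nu''$ and the derivative of the eigenfunction by $P$.

Using $J=1$, we may also require that $|\{k:|\nu(k)|\le\tau_0\}|\le P\tau_0$, for a given $\tau_0\ll\eta$. If $|\nu(k)|\le\tau_0/2$, this set contains an interval of length $c\min(\tau_0/|\nu'(k)|,\sqrt{\tau_0/P})$. For $1/\tau_0$ a large power of $1/h$, this forces $|\nu'(k)|\ge1/P$. So the zeros $k_j$ of $\nu$ are simple and $1/P$-separated, and (i) holds for $k'=0$. By reality $\nu$ is even, so $0$ and $\pi$ are not zeros.

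If $\chi_\kappa(k)\ge1$, then \eqref{e:poinc} gives
\[
\la A_1(k',k)v,v\ra\ge\tfrac12\|\nabla v\|^2+\rho^3\|1_{\mc W_\kappa}v\|^2-2\rho^2\|v\|^2.
\]
The non-local terms have bounded horizontal range, and norm at most $P$ independently of $T_1$ and $P_0$. Apply Agmon's estimate with a weight of slope $1/P$ inside the wall. For large $P_0$, it shows that normalised eigenfunctions with eigenvalues in $[-1,1]$ are $\Oi$ in $H^1$ within distance $P_0/2$ of the hyperplanes.

Such an eigenfunction can therefore be cut off to one column and extended with any other $k'$, at the cost of an error $\Oi$. This operation preserves orthogonality up to the same error. Hence the eigenvalues near zero, with their multiplicities, are independent of $k'$ up to $\Oi$. Near $k_j$, the corresponding eigenfunctions are Bloch sums of the cut eigenfunction of $A_1(0,k)$. Its translates are the $\mathsf u_{j,n}(k)$.
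\end{proof}

\subsection{Mirrors}
Let $T_2\ge20\rho T_1$ be an integer that is a large power of $P_1$ in size. There are $N_2$ triples $(j,\pm,n\bmod5)$ with $j>0$; if there are none, put $A_2=A_1$. Otherwise put $T_3=3N_2T_2$, and assign to the triples the intervals $I=[3iT_2,(3i+1)T_2)$, $0\le i<N_2$.

Let $1/\mu$ be a power of $1/h$ that is much larger than $T_3$. Move the $k_j$ symmetrically, by $O(\mu^2)$, into $2\pi\lceil\mu^{-2}\rceil^{-1}\Z$. Regard $\mathsf u_{j,n}=\mathsf u_{j,n}(k_j)$ as a Bloch function on the whole column, normalised on each layer. For $r\in\Z$ define
\[
f^+_{j,n,r}=T_2^{-1}1_{I+rT_3}(t)\re\mathsf u_{j,n},\qquad f^-_{j,n,r}=T_2^{-1}1_{I+rT_3}(t)\im\mathsf u_{j,n},
\]
where in each case $I$ is the interval of the corresponding triple. Put
\[
\mc M=\sum_{j>0,\,n,\,r}\big(f^+_{j,n,r}\otimes f^+_{j,n,r}-f^-_{j,n,r}\otimes f^-_{j,n,r}\big),\qquad A_2=A_1+\mu\mc M.
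\]
This operator is real and periodic.

\begin{proposition}\label{p:gapped}
The operator $A_2$ is gapped.
\end{proposition}

\begin{proof}
If there are no points $k_j$, this is Lemma~\ref{l:fermi}(i). Otherwise let $\tau=\mu^{2/3}$, and let $\mc R$ be the space generated by the $\mathsf u_{j,n}(k_j+q)$ with $|q|\le\tau$. Up to $\Oi$, it reduces $A_1$, and $|A_1|\ge\tau/(2P_1)$ on $\mc R^\perp$. In this proof $P$ does not depend on $\mu$.

Each $u\in\mc R$ has the form
\[
u=\sum_{j,n}F_{j,n}(t)\mathsf u_{j,n}+O(P\tau)\|u\|,\qquad\|u\|^2=\sum_{j,n}\|F_{j,n}\|_{\ell^2}^2,
\]
where the sequences $F_{j,n}$ have frequencies in $[-\tau,\tau]$. To compute $\la u,f^\pm_{j,n,r}\ra$, freeze the sequences at $t=rT_3$. The total error in $\ell^2$ is $O(P\tau)\|u\|$. For $i\ne j$, the average of $e^{\ii(k_i-k_j)t}$ over an interval of length $T_2$ is $O(P_1/T_2)$. The main terms thus have moduli $\frac12|F_{j,n}\pm F_{-j,n}|(rT_3)$.

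Since $\tau T_3<\pi$, the sampling identity $\sum_rF(rT_3)\overline{F'(rT_3)}=T_3^{-1}\la F,F'\ra$ holds for these sequences. Consequently
\[
\la\mc Mu,u\ra=T_3^{-1}\Big(\sum_{j>0,\,n}\re\la F_{j,n},F_{-j,n}\ra+O(P_1^4/T_2+P\tau)\|u\|^2\Big).
\]
The Schur complement of $A_2$ on $\mc R$ is therefore the direct integral of the matrices
\[
\begin{pmatrix}\nu_j'(k_j)q&\mu/(2T_3)\\ \mu/(2T_3)&-\nu_j'(k_j)q\end{pmatrix},
\]
up to an error $o(\mu/T_3)+O(P\tau^2+P\mu\tau+P\mu^2/\tau)=o(\mu/T_3)$. These matrices have inverses of norm at most $2T_3/\mu$.
\end{proof}

\subsection{Wiring}

\begin{proposition}\label{p:wire}
There is a gapped network.
\end{proposition}

\begin{proof}
Up to $\Oi$, we have $A_2=A_0+G\mathsf sG^*+\sum_i\pm f_i\otimes f_i$ with real $f_i$. Each $f_i$ is a multiple of $\re f_{\kappa,e,r}$ or $\im f_{\kappa,e,r}$ (a \emph{wall} vector), or of $f^\pm_{j,n,r}$ (a \emph{mirror} vector). Introduce variables $z_i$ by Lemma~\ref{l:moves}(a). Write
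\[
f_i=A_0\phi_i+G\omega_i,\qquad\phi_i=A_0(A_0^2+GG^*)^{-1}f_i,\qquad\omega_i=G^*(A_0^2+GG^*)^{-1}f_i.
\]
The substitution $u\mapsto u-\sum z_i\phi_i$ gives a gapped form
\begin{equation}\label{e:almost}
\la A_0u,u\ra+\la\mathsf sG^*u,G^*u\ra+2\re\sum_i\bar z_i\la G^*u,\tilde\omega_i\ra+\la\mc D'z,z\ra,
\end{equation}
where $\tilde\omega_i=\omega_i-\mathsf sG^*\phi_i$ and $\mc D'$ is real symmetric.

By Lemma~\ref{l:ports}, $A_0^2+GG^*\ge(A_0^2+1)/P$. So this operator stays invertible after conjugation by exponential weights of slope $1/P$, with $P$ independent of $P_0$ (the Combes--Thomas argument). At the cost of $\Oi$, we may therefore discard $\tilde\omega_i$ beyond distance $P_0$ from $\supp f_i$, and discard $\mc D'_{ii'}$ when the two supports are more than $2P_0$ apart. It remains to assign territories.

\emph{Wall variables.} A row of cells crossing one slab of a wall contains at most $3P_0^2$ pixels. Assign to them distinct vertical lines of cells along the continuation of that row, within distance $3P_0^2$. Each line is then used for at most $d-1$ pairs $(\kappa,e)$. Give the two variables with label $(\kappa,e,r)$ the segment $|t-rT_1|\le3\rho T_1$ of their line. Each cell lies in $O(\rho)$ such segments.

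\emph{Moments.} The map $f_i\mapsto\tilde\omega_i$ commutes with $U$. So for a wall vector, the restriction of $\tilde\omega_i$ to a vertical line is the real part of $e^{\ii\kappa t}$ times a function whose $J$th derivative is $O(P(\rho T_1)^{-J})$. On each interval $[r'T_1,(r'+1)T_1)$, replace that function by its Taylor polynomial of degree less than $J$. This changes \eqref{e:almost} by $O(P\rho^{-J})$, which is harmless for a large constant $J$.

The wall variables now interact with $u$ only through the real and imaginary coefficient parts of the functionals
\[
\sum_{0\le t<T_1}(t/T_1)^\beta e^{\ii\kappa t}\la u,g_{(x',r'T_1+t),l}\ra,\qquad0\le\beta<J,
\]
that is, through these sums with $\cos\kappa t$ or $\sin\kappa t$ in place of $e^{\ii\kappa t}$. Here $x'$ is within $P_0$ of $\mc W_\kappa$. Introduce copies of these functionals by Lemma~\ref{l:moves}(b). Give each copy and its multiplier the corresponding segment of length $T_1$. This adds $O(1)$ territories per cell.

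\emph{Connections.} If a wall variable interacts with another wall variable or with a copy, their segments share at least $T_1$ heights and are within horizontal distance $P_0^3$. Join them by a shortest horizontal path at one of these heights, and add it to one of the two territories. Whatever heights are used, a given path can meet at most $P_0^{C(d)}$ others, a bound independent of $T_1$. Take $T_1$ larger than this. Choosing the heights successively and periodically, we make all the paths disjoint.

\emph{Mirror variables.} Take the box formed by the column and the interval $I+rT_3$, and enlarge it by $L/2$ horizontally and by $T_2/2$ vertically. These territories are disjoint. Each contains $\supp\tilde\omega_i$ and the segments of all wall variables interacting with $z_i$.

Every term of the form can now be assigned to a cell, and each cell lies in $O(\rho)\le1/h$ territories.
\end{proof}

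\begin{proof}[Proof of Theorem~\ref{t:open}]
Propositions~\ref{p:wire} and~\ref{p:network} give a gapped form \eqref{e:latticeform}. All exponents of $1/h$ in its bounds depend only on $d$. We can therefore fix $M=M(d)$ so that Proposition~\ref{p:real} applies. This in turn fixes $\delta$ and $h$ as powers of $\rho$ with exponents depending only on $d$.

We obtain a periodic $W'$, with $\|W'\|_{C^k}\le C_kh$, such that $\|(H_0+V_1+W'-E)^{-1}\|\le P$. Put $W=V_1+W'+\rho^2-E$. Then $\|W\|_{C^k}\le C_k\rho^{-1}$. The period of $W$ and the resolvent bound are both less than $\rho^K$, for some $K=K(d)$.
\end{proof}

\section{Consequences of the main theorem}\label{s:cons}

\begin{proof}[Proof of Theorems~\ref{t:generic} and~\ref{t:main}]
Let $\mc U_N$ be the set of $V\in\mathrm{LP}^\infty$ such that $\dist(\rho^2,\spec H(V))>\rho^{-K}$ for some $\rho\ge N$. It is open, since the spectrum moves by at most the supremum norm of a perturbation. It is dense by Theorem~\ref{t:open}. By Baire's theorem, $\bigcap_N\mc U_N$ is a dense $G_\delta$ set.
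\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:conj}]
For every $x$, the function $\mc N(\rho;x)$ is constant while $\rho^2$ crosses the interval in \eqref{e:gaps}. So is the integrated density of states. Over the same interval, any finite sum $\sum_kf_k\rho^{d-2k}$ with $f_0>0$ increases by $(df_0+o(1))\rho_n^{d-2-K}$. No such sum can therefore approximate either function with remainder $o(\rho^{d-2-K})$.
\end{proof}

\appendix

\section{A polynomial upper bound}\label{a:upper}

Let $d\ge2$, let $V\in C_b^\infty(\R^d)$ be real, and write $x=(x',2\rho t)$. Solve $\ii\partial_ta=(-\Delta_{x'}+V)a$ with a fixed normalised Schwartz initial value. Commuting with derivatives gives $\|a(t)\|_{H^k}\le C(1+|t|)^k$, and hence $\|\partial_t^2a\|\le C((1+|t|)^4+\rho)$. For $u=e^{\ii\rho x_d}\varphi(t/t_0)a$, with $\varphi$ as in Section~\ref{s:gap} and $t_0\ge1$, it follows that
\[
\|(H(V)-\rho^2)u\|\le C(t_0^{-1}+\rho^{-2}t_0^4+\rho^{-1})\|u\|.
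\]
The choice $t_0=\rho^{2/5}$ gives $\dist(\rho^2,\spec H(V))\le C\rho^{-2/5}$.

\begin{thebibliography}{PoSh}

\bibitem[AGQ]{AGQ} H. Ammari, Y. Gao and J. Qiu, \emph{The Maxwell Bethe--Sommerfeld problem I: Thin-layer induction and results for planar TE modes}, arXiv:2611.20188.

\bibitem[Ch]{Ch} V. Choi, \emph{Minor-embedding in adiabatic quantum computation: I. The parameter setting problem}, Quantum Inf. Process. 7 (2008).

\bibitem[CGK]{CGK} J.-M. Combes, F. Germinet and A. Klein, \emph{Generalized eigenvalue-counting estimates for the Anderson model}, J. Stat. Phys. 135 (2009).

\bibitem[DFG]{DFG} D. Damanik, J. Fillman and A. Gorodetski, \emph{Multidimensional almost-periodic Schr\"odinger operators with Cantor spectrum}, Ann. Henri Poincar\'e 20 (2019); arXiv:1809.02720.

\bibitem[Fe]{Fe} H. Feshbach, \emph{Unified theory of nuclear reactions}, Ann. Physics 5 (1958).

\bibitem[GPS]{GPS} J. Galkowski, L. Parnovski and R. Shterenberg, \emph{Classical wave methods and modern gauge transforms: spectral asymptotics in the one dimensional case}, Geom. Funct. Anal. 33 (2023).

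\bibitem[KL]{KL} Yu. Karpeshina and Y.-R. Lee, \emph{Spectral properties of a limit-periodic Schr\"odinger operator in dimension two}, J. Anal. Math. 120 (2013).

\bibitem[KK]{KK} A. Khrabustovskyi and E. Khruslov, \emph{Creating and controlling band gaps in periodic media with small resonators}, arXiv:2212.08100.

\bibitem[Mi]{Mi} N. Minami, \emph{Local fluctuation of the spectrum of a multidimensional Anderson tight binding model}, Comm. Math. Phys. 177 (1996).

\bibitem[Pa]{Pa} L. Parnovski, \emph{Bethe--Sommerfeld conjecture}, Ann. Henri Poincar\'e 9 (2008); arXiv:0801.3096.

\bibitem[PS]{PS16} L. Parnovski and R. Shterenberg, \emph{Complete asymptotic expansion of the spectral function of multidimensional almost-periodic Schr\"odinger operators}, Duke Math. J. 165 (2016); arXiv:1401.0769.

\bibitem[PoSh]{PoSh} G. Popov and M. Shubin, \emph{Asymptotic expansion of the spectral function for second-order elliptic operators in $\R^n$}, Funct. Anal. Appl. 17 (1983).

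\bibitem[SA]{SA} J. Schenker and M. Aizenman, \emph{The creation of spectral gaps by graph decoration}, Lett. Math. Phys. 53 (2000).

\bibitem[Tr]{Tr} J. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. 12 (2012).

\bibitem[Va]{Va} B. Vainberg, \emph{A complete asymptotic expansion of the spectral function of second order elliptic operators in $\R^n$}, Mat. Sb. 123 (1984).

\bibitem[We]{We} F. Wegner, \emph{Bounds on the density of states in disordered systems}, Z. Phys. B 44 (1981).

\end{thebibliography}

\end{document}
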